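\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{indentfirst}

\newenvironment{demo}{\noindent{\bf Proof }}{\hfill$\square$\medskip}
\newcommand{\re}{\mathbb R}
\newcommand{\oH}{{\overline H}}
\newcommand{\vle}{{\rm vol}}
\newcommand{\ve}{\varepsilon}
\newcommand{\D}{\mathcal P}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lema}[teor]{Lemma}
\newtheorem{coro}[teor]{Corollary}
\newtheorem{nota}{Remark}

\begin{document}

\title{Volume-preserving mean curvature flow of slit spheres: Mayer's conjecture and embedded singularities of multiplicity two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the volume-preserving mean curvature flow of a sphere of revolution in $\re^{n+1}$, $n\ge 1$, with a thin slit along its equator. We prove that: a) there is an open set of embedded closed plane curves whose curvature blows up in finite time under the area-preserving curve shortening flow, which settles a conjecture of Mayer; b) for every $n\ge1$ there is a solution which becomes singular at a finite time $T$ and is embedded for all $t<T$; c) for this solution, c1) the tangent flow at each singular point is a hyperplane of multiplicity two, and c2) the maximum of the curvature is comparable to $(T-t)^{-2/3}$. Hence the theorem of Grayson and the multiplicity one theorem of Bamler and Kleiner do not survive the volume constraint, even for solutions which stay embedded.
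\end{abstract}

\section{Introduction and statement of the problems}

Let $X_t:M\longrightarrow\re^{n+1}$, $t\in[0,T[$, be smooth immersions of a closed oriented $n$-manifold, with images $M_t$. We write $N$ for the unit normal (the outer one when $M_t$ is embedded), $L$ for the Weingarten map and $H$ for its trace, so that $H>0$ on a round sphere. The family moves by {\it volume-preserving mean curvature flow} if
\begin{equation}\label{vp}
\frac{\partial X_t}{\partial t}=(\oH-H)\,N,\qquad \oH=\frac1{\vle(M_t)}\int_{M_t}H .
\end{equation}
For $n=1$ this is the area-preserving curve shortening flow. The interval $[0,T[$ will always be maximal.

Convex initial conditions converge to round spheres, by Gage \cite{Ga} for $n=1$ and Huisken \cite{Hu} for $n\ge2$, and so do those which are $C^{1,\alpha}$-close to a sphere \cite{ES}. Without the term $\oH$, embeddedness alone is a very strong hypothesis. An embedded closed curve stays smooth until it shrinks to a point (Grayson \cite{Gr}), and the tangent flows of a closed embedded surface of $\re^3$ have multiplicity one (Bamler and Kleiner \cite{BK}; see also \cite{SWX}). For \eqref{vp}, the closest results that we know are these:
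\begin{itemize}
\item[{\bf A1.}] Embeddedness can be lost, as Gage \cite{Ga} suggested and Mayer and Simonett \cite{MS} proved. Some curves which are {\it not} embedded at $t=0$ become singular in finite time (Escher and Ito \cite{EI}).
\item[{\bf A2.}] An embedded closed curve converges to a circle if each of its arcs has total curvature at least $-\pi$ (Dittberner \cite{Di}), or if it is star-shaped and centrally symmetric (Gao and Pan \cite{GP}).
\item[{\bf A3.}] For a revolution hypersurface in a slab, generated by a graph over the axis, $\oH$ lies between positive constants and the first singularities are finitely many points of the axis (Athanassenas \cite{Ath1,Ath2}, Cabezas-Rivas and Miquel \cite{CM}).
\item[{\bf A4.}] Blow-ups of \eqref{vp} at a finite singular time solve the ordinary mean curvature flow (Lambert and M\"ader-Baumdicker \cite{LM}).
\end{itemize}

Two problems remain. The first is a conjecture of Mayer \cite{Ma}, who followed numerically an embedded curve that crossed itself and then lost a loop: {\it not every smooth embedded closed curve has a solution of \eqref{vp} defined for all time}. To our knowledge the evidence for it has remained numerical (cf. the introduction of \cite{LM}). The second is suggested by A4: {\it if a solution does stay embedded, are its singularities restricted as in \cite{Gr} and \cite{BK}?} For curves this would mean that there are none.

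We confirm the conjecture and answer the question in the negative. For every $n\ge1$ we shall prove that
\begin{itemize}
\item[{\bf B1.}] There is an embedded sphere which loses embeddedness and afterwards becomes singular in finite time (Theorem \ref{t:ex}). For $n=1$, all nearby curves do the same, with no symmetry assumed (Theorem \ref{t:open}).
\item[{\bf B2.}] There is a solution with $T<\infty$ such that $M_t$ is an embedded sphere for every $t\in[0,T[$ and $\oH$ lies between positive constants (Theorem \ref{t:ex}).
\item[{\bf B3.}] The singular set of this solution is a round $(n-1)$-sphere, at each point of which the tangent flow is a hyperplane of multiplicity two. Moreover $(T-t)^{2/3}\max|L|$ lies between positive constants (Theorem \ref{t:two}).
\item[{\bf B4.}] In B1 and B2, $M_0$ can be arbitrarily close to the unit sphere in Hausdorff distance, $n$-volume and enclosed volume. For $n=1$ and any $\delta>0$, all its arcs can have total curvature greater than $-\pi-\delta$, so the constant in A2 is optimal for long time existence (Corollary \ref{c:sharp}).
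\end{itemize}

The method is the one behind A3, as developed in \cite{CM} after \cite{AAG,Ath1,Ath2}. The curvature of the generating curve is the derivative of an angle, so an integration by parts bounds $\oH$ on both sides. From then on \eqref{vp} can be handled as a local equation with a bounded forcing term, and the Sturmian theorem allows us to follow the critical points of a graph. We apply this to a graph over the hyperplane {\it orthogonal} to the axis, namely the wall of a slit. The positive lower bound for $\oH$ pushes the two walls together, as in Gage's example, while curvature makes the bottom of the slit run outwards. If the walls meet first we obtain B1. The solution in B2 is the borderline case, in which the bottom reaches the narrowest point just when the walls meet there. Connectedness arguments for finding a borderline flow appear in \cite{AAG}, and in \cite{CS}, where the ordinary flow is shown to produce multiplicity two as $t\to\infty$.

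Section \ref{s:set} describes the initial conditions. We bound $\oH$ in section \ref{s:oH}, follow the critical points in section \ref{s:pocket} and estimate the curvature in section \ref{s:curv}. B1, B2 and B4 are proved in section \ref{s:ex}, and B3 in section \ref{s:two}.

\section{Slit spheres and some formulae}\label{s:set}

We shall use three known facts.
\begin{itemize}
\item[F1.] Every smooth closed immersed hypersurface has a unique maximal solution of \eqref{vp}. If this exists on $[0,t_1]$, then the solutions with $C^\infty$-close initial conditions exist on $[0,t_1]$ and are $C^\infty$-close to it (cf. \cite{Hu,ES}).
\item[F2.] If $T<\infty$, then $|L|$ is unbounded on $[0,T[$ (cf. \cite{Hu} or \cite[section 6]{CM}).
\item[F3.] (Sturmian theorem, \cite{Ang}.) Let $v\not\equiv0$ solve $v_t=\alpha v_{xx}+\beta v_x+\gamma v$, with smooth coefficients and $\alpha>0$, either on a circle or on a compact interval at whose ends $v$ never vanishes. For $t>0$ the number of zeroes of $v$ is finite and non-increasing, and it drops across any time at which there is a multiple zero.
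\end{itemize}

Our hypersurfaces are immersed spheres of the form
$$\{(r(s)e,\pm z(s))\in\re^n\times\re;\ e\in S^{n-1},\ 0\le s\le\ell\},$$
where the {\it generating curve} $(r,z)$ is parametrized by arc length. We define a continuous angle $\theta$ by
$$(r_s,z_s)=(\cos\theta,-\sin\theta),\qquad N=(\sin\theta,\cos\theta),\qquad\text{and put}\quad \omega=\theta-\pi/2 .$$
The curve starts at the {\it pole} $s=0$, where $r=0$ and $\theta=0$. It ends at the {\it rim} $s=\ell$, where $z=0$ and $\theta=\pi/2$. The principal curvatures are
$$k_1=\theta_s,\qquad k_2=\frac{\sin\theta}{r},\qquad\text{and}\quad H=k_1+(n-1)k_2 .$$
If $n\ge2$, then $r>0$ for $s>0$ because the sphere is immersed. If $n=1$, we have a closed curve with two axes of symmetry, and all terms with a factor $n-1$ are to be omitted. On an arc where $\pi/2<\theta<3\pi/2$ we may regard $S=\sin\theta$ as a function of $r$, and then
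\begin{equation}\label{Sr}
\frac{dS}{dr}=k_1,\qquad \frac{dz}{dr}=\frac{S}{\sqrt{1-S^2}} .
\end{equation}

By F1 the flow preserves this form. On invariant functions, $\Delta f=f_{ss}+(n-1)r^{-1}\cos\theta\,f_s$. Put $\D=\partial_t-\Delta$. From \eqref{vp}, $\theta_t=H_s$ and $\partial_t\,ds=k_1(\oH-H)\,ds$ we get
\begin{align}
\D z&=\oH\cos\theta,\qquad \D r=\oH\sin\theta-\frac{n-1}{r},\qquad \D\theta=-(n-1)\frac{\sin\theta\cos\theta}{r^2},\label{ev1}\\
\D k_1&=|L|^2k_1-\oH k_1^2-2(n-1)\frac{\cos^2\theta}{r^2}(k_1-k_2),\qquad \D H=(H-\oH)|L|^2.\label{ev2}
\end{align}

The initial conditions depend on a constant $\Lambda_0\ge1$ and a small $\ve>0$, which measures the width of the slit. We write $x_+=\max\{x,0\}$.

\medskip
{\bf Setting S.} {\it $M$ is a sphere as above, whose generating curve satisfies:
\begin{itemize}
\item[(i)] $\ell\le\Lambda_0$, \ $0\le\theta\le\min\{\Lambda_0r,\pi+\Lambda_0\ve\}$, \ $k_1\le\Lambda_0$ \ and \ $(k_1)_+^2\le\Lambda_0((\pi-\theta)_++\ve)$;
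\item[(ii)] there is $s_0\in[\ell-\Lambda_0\ve,\ell[$ such that $k_1\ge\ve$ on $[0,s_0]$, while $\theta>\pi/2$ and $k_1\ge-\Lambda_0/\ve$ on $[s_0,\ell[$;
\item[(iii)] either $\theta\le\pi$ everywhere, or $\theta-\pi$ has exactly two zeroes, both simple, and $k_1\ge0$ up to the first one.
\end{itemize}}

\begin{lema}\label{l:fam}
Given $\delta>0$, there is $\Lambda_0$ such that, for every sufficiently small $\ve$, the setting S contains a $C^\infty$-continuous family $M^\sigma$, $\sigma\in[\sigma_1,\sigma_2]$, with the following properties. For $\sigma=\sigma_1$, $z$ takes negative values. For $\sigma=\sigma_2$, $\theta<\pi$ everywhere. Each $M^\sigma$ is $\delta$-close to the unit sphere in Hausdorff distance, $n$-volume and (signed) enclosed volume.
\end{lema}
\begin{demo}
Round off the corner $(1,0)$ of the unit quarter disc, inside a disc of small radius $\delta'$ about it. We do this so as to obtain a smooth convex arc which starts at $(0,1)$, has $k_1>0$ until it reaches the $r$-axis at a point $(\sigma_3,0)$, and continues along that axis towards the origin. On the part $\theta\ge\pi/2$ we have $\sin\theta=S_0(r)$ for $r\le b_0$, where $S_0=0$ for $r\le\sigma_3$, $S_0'>0$ on $]\sigma_3,b_0]$ and $S_0(b_0)=1$.

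Fix $1-2\delta'<\sigma_1<\sigma_2<\sigma_3<\sigma_4<b_0$ and a smooth cut-off function $\psi$ which is $1$ for $r\le\sigma_4$ and $0$ near $b_0$. Fix also a smooth convex function $\varphi$ with $\varphi(x)=1-x$ on $[0,1/2]$ and $\varphi=0$ on $[2,\infty[$. With $\kappa\ge1$ to be chosen, put, for $\sigma\le r\le b_0$,
$$S_\sigma(r)=S_0(r)+\kappa\ve(r-\sigma_2)\psi(r)+\big(1+\kappa\ve(\sigma_2-\sigma)\big)\,\varphi\Big(\frac{r-\sigma}{\ve}\Big).$$
For small $\ve$, the function $S_\sigma$ equals $1$ at both ends and has absolute value less than $1$ in between. It is convex on $[\sigma,\sigma_3]$, it is positive on $[\sigma_3,b_0]$, and $S_\sigma'\ge\ve$ on $[\sigma+2\ve,b_0]$. Through \eqref{Sr} it defines an arc with rim $(\sigma,0)$. Near the rim this is a circular arc centred on $z=0$, so it joins its mirror image smoothly. Near $r=b_0$ it is a vertical translate, by $O(\ve)$, of the convex arc, and we continue it to the pole along that translate. This defines $M^\sigma$.

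The part over $[\sigma,\sigma+2\ve]$ has curvature $O(1/\ve)$ and length at most $C_\varphi\ve$, where $C_\varphi$ does not depend on $\kappa$ once $\kappa\ve$ is small. This gives (ii), and the convexity of $S_\sigma$ on $[\sigma,\sigma_3]$ gives (iii). In (i) only the last inequality needs comment. On $[\sigma,\sigma_4]$ we have $k_1\le S_0'+\kappa\ve$ and $S_0\le S_\sigma+\kappa\ve\le(\pi-\theta)_++\kappa\ve$. Also $(S_0')^2\le2S_0\max_{[\sigma_3,\sigma_4]}|S_0''|$, as one sees by differentiating both sides. On the rest of the curve $\pi-\theta$ has a positive lower bound.

For $\sigma=\sigma_2$ we have $S_\sigma>0$, hence $\theta<\pi$. For $\sigma=\sigma_1$, the height at $r=\sigma_2$ is at most $C_\varphi\ve-\kappa\ve(\sigma_2-\sigma_1-2\ve)^2/2$, which is negative if we fix $\kappa$ large. Finally, the three distances to the unit sphere are $O(\delta')+O(\ve)$.
\end{demo}

From now on $M_t$ is the solution of \eqref{vp} with initial condition in the setting S. The letters $C,c,C_i,c_i$ denote positive constants depending only on $n$ and $\Lambda_0$. We assume $\ve\le\ve_0(n,\Lambda_0)$, and shall decrease $\ve_0$ finitely many times. Primed constants may depend on the solution.

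\section{Bounds for the angle and for $\oH$}\label{s:oH}

Here we obtain estimates on a time interval whose length does not depend on $\ve$. The curvature near the rim is of order $-1/\ve$, so we can only ask for an upper bound of $k_1$.

\begin{lema}\label{l:ang}
We have $0\le\theta\le\pi+\Lambda_0\ve$ on $[0,T[$. If $\max\theta\le\pi$ at some time, then $\max\theta<\pi$ at all later times.
\end{lema}
\begin{demo}
The boundary values of $\theta$ are $0$ and $\pi/2$. By \eqref{ev1}, $\D\theta\ge0$ where $-\pi/2\le\theta\le0$, and $\D\theta\le0$ where $\pi\le\theta\le3\pi/2$. Moreover, away from the pole, $\theta-\pi$ solves a linear homogeneous parabolic equation with smooth coefficients. The weak and strong maximum principles give the two claims.
\end{demo}

In particular $|\omega|\le2\pi/3$. Since $(\omega\sin\omega+\cos\omega)'=\omega\cos\omega$, this implies
\begin{equation}\label{g}
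1\le\omega\sin\omega+\cos\omega\le\pi/2 .
\end{equation}
The next lemma is the integration by parts of \cite[section 4]{CM}, written for a curve which need not be a graph.

\begin{lema}\label{l:oH}
Suppose that $\theta\le\lambda r$ at some time. Then $r>0$ for $s>0$, and $0<\oH\le\pi n\lambda$. Moreover $\oH=\pi/(2\ell)$ if $n=1$, and $\oH\ge(n-1)/\max r$ if $n\ge2$.
\end{lema}
\begin{demo}
Where $r\le1/\lambda$ we have $r_s\ge\cos1>1/2$, and at the rim $r>1/\lambda$. So $\{r\le1/\lambda\}$ is an initial arc $\Gamma$ along which $r$ increases from $0$ to $1/\lambda$. If $n=1$, then $\oH=\pi/(2\ell)\le\pi\lambda/2$. If $n\ge2$, we integrate $k_1r^{n-1}=\omega_sr^{n-1}$ by parts. The boundary terms vanish and $r_s=-\sin\omega$, so
$$\oH\int_0^\ell r^{n-1}ds=(n-1)\int_0^\ell(\omega\sin\omega+\cos\omega)\,r^{n-2}ds .$$
The lower bound follows from \eqref{g}. For the upper bound use \eqref{g}, the inequality $r^{n-2}\le\lambda r^{n-1}$ outside $\Gamma$, and $(n-1)\int_\Gamma r^{n-2}ds\le2\lambda^{1-n}\le2n\lambda\int_\Gamma r^{n-1}ds$.
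\end{demo}

\begin{prop}\label{p:oH}
Let $\Lambda=4\Lambda_0$. There are $t_0,h_1,h_2>0$, depending only on $n$ and $\Lambda_0$, such that for $t<\min\{T,t_0\}$
\begin{equation}\label{apriori}
k_1\le\Lambda,\qquad\theta\le\Lambda r,\qquad|k_2|\le\Lambda,\qquad r\le C,\qquad h_1\le\oH\le h_2 .
\end{equation}
Moreover $\max r-h_2t$ is non-increasing on that interval.
\end{prop}
\begin{demo}
Let $\lambda'=6n\lambda^3$, $\lambda(0)=2\Lambda_0$, and define $t_0$ by $\lambda(t_0)=\Lambda$. We claim that $k_1<\lambda$ on $[0,\ell]$ and $\theta<\lambda r$ on $]0,\ell]$. This holds at $t=0$, and it is an open condition because $\theta/r\to k_1$ at the pole. At a first time of failure the weak inequalities hold, so $|k_2|\le\theta/r\le\lambda$ and $0<\oH\le\pi n\lambda$. There are two cases.

Suppose that $k_1=\lambda$ at some point, which is then a maximum of $k_1$ on $M_t$. If it is not the pole, \eqref{ev2} gives $\partial_tk_1\le n\lambda^3<\lambda'$, which is impossible. At the pole $H=nk_1$ for all times and $H$ attains its maximum, so the equation for $H$ gives the same contradiction.

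Suppose that $\theta=\lambda r$ at some $s>0$. If $s<\ell$, we use $\theta-\sin\theta\cos\theta\le\theta^3$ and $|\sin\theta|\le\lambda r$ to get
$$0\le\D(\theta-\lambda r)=(n-1)\frac{\theta-\sin\theta\cos\theta}{r^2}-\lambda\oH\sin\theta-\lambda'r\le\big((1+\pi)n\lambda^3-\lambda'\big)r<0 .$$
If $s=\ell$, then $r=\pi/(2\lambda)$ and $0\le\partial_t(\theta-\lambda r)=\lambda(H-\oH)-\lambda'r\le n\lambda^2-\lambda'r<0$.

This proves the claim, and with it $\oH\le h_2:=\pi n\Lambda$. Now $\D r\le h_2$ gives the statements about $r$. The lower bound for $\oH$ follows from Lemma \ref{l:oH}, since for $n=1$ the length does not increase.
\end{demo}

Notice that $r\ge\pi/(2\Lambda)$ wherever $\theta\ge\pi/2$. Hence the right-hand sides in \eqref{ev1} are bounded there by a constant $C$.

\section{Following the critical points of the height}\label{s:pocket}

We say that $M_t$ has a {\it pocket} if $\max\theta>\pi$. By Lemma \ref{l:ang}, the times with a pocket form an interval $[0,T_*[$, with $0\le T_*\le T$.

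\begin{lema}\label{l:shape}
For $t<T_*$, the function $\theta-\pi$ has exactly two zeroes $s_\xi<s_\eta$, both simple. Moreover $k_1\ge0$ on $[0,s_\xi]$ and $\theta>\pi/2$ on $[s_\xi,\ell[$.
\end{lema}
\begin{demo}
All this holds at $t=0$ by (ii) and (iii). The function $\theta-\pi$ is negative near the pole and at the rim, so F3 applies to it. It has two zeroes for small $t$ and at least two for every $t<T_*$. Therefore the number never drops, and the zeroes are simple and move smoothly.

On $[0,s_\xi]$ we have $k_2\ge0$. Then \eqref{ev2} gives $\D k_1\ge\gamma k_1$, with $\gamma$ bounded above on compact time intervals. Since $k_1\ge0$ at both ends of this arc, $k_1\ge0$ on it. On $[s_\xi,\ell]$ the function $\omega$ solves a linear homogeneous equation with boundary values $\pi/2$ and $0$, so it is positive before the rim.
\end{demo}

Thus the set $\{\theta>\pi/2\}$, together with the rim, is a graph
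$$z=u(r,t),\qquad a(t)\le r<b(t):=\max r,\qquad u(a(t),t)=0,$$
which we call the {\it wall}. Let $\eta(t)<\xi(t)$ be the values of $r$ at $s_\eta$ and $s_\xi$. The function $u$ increases on $[a,\eta]$, decreases on $[\eta,\xi]$ and increases on $[\xi,b[$. We call the point over $\eta$ the {\it top}, the point over $\xi$ the {\it waist}, and the arc from the top to the rim the {\it cap}. The heights
$$m(t)=u(\eta(t),t),\qquad w(t)=u(\xi(t),t)$$
satisfy $m>0$, $w<m$ and $\min z=\min\{w,0\}$.

\begin{prop}\label{p:pocket}
We have $T_*\le C\ve<t_0$. For $t<T_*$,
\begin{gather}
m'\le-h_1,\qquad -h_2\le w'\le-h_1/2,\qquad a'\ge-n\Lambda,\label{speeds}\\
b\ge\xi+1/\Lambda,\qquad\max|k_1|\ge1/m,\label{geom}\\
u(r,t)\le m+\Lambda(r-a)^2\quad\text{ if }\ 0\le r-a\le1/(2\Lambda).\label{parab}
\end{gather}
Moreover $M_t$ is embedded if $w(t)>0$, and it crosses itself transversally if $w(t)<0$.
\end{prop}
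\begin{demo}
At the top and at the waist $z_s=0$, $k_2=0$ and $N=(0,-1)$, so their heights change at the rate $k_1-\oH$. At the top $k_1<0$. Hence $m'\le-h_1$ for $t<\min\{T_*,t_0\}$, and $m(0)\le\Lambda_0\ve$ by (ii). As $m>0$, we get $T_*\le\Lambda_0\ve/h_1<t_0$.

To control the waist, consider $f=(k_1)_+^2+\Lambda^2(\theta-\pi)$. By (i), $f\le C\ve$ at $t=0$. At any time, $f<0$ where $\theta\le\pi/2$, and $f\le C\ve$ where $k_1\le0$. At the remaining points $0<k_1\le\Lambda$ and $r\ge c$, so \eqref{ev1} and \eqref{ev2} give $\D f\le C$. Therefore $f\le C(\ve+t)\le C\ve$. At the waist this says that $0<k_1\le C\sqrt\ve\le h_1/2$, which gives the bounds for $w'$. At the rim, $a'=\oH-H\ge-n\Lambda$.

By \eqref{Sr}, $\sin\theta\le\Lambda(r-\xi)$ on the wall for $r\ge\xi$. This yields $b\ge\xi+1/\Lambda$, and also $u\le w+\Lambda(r-\xi)^2$ for $0\le r-\xi\le1/(2\Lambda)$. Since $u\le m$ on $[a,\xi]$, \eqref{parab} follows. Next we use the identity
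\begin{equation}\label{cos}
(\cos\theta)_s=k_1z_s .
\end{equation}
Integrated over the cap, it gives $1\le m\max|k_1|$. Integrated over the convex arc, it gives
\begin{equation}\label{high}
z\ge w+1/\Lambda\quad\text{ at all points which are not on the wall.}
\end{equation}

Let $w>0$. Apart from its ends, the generating curve lies in $\{r>0,z>0\}$. The wall is simple, and so is the convex arc $[0,s_\xi]$, which turns by $\pi$. By \eqref{high} and $m<1/\Lambda$, a point off the wall cannot coincide with a point of the arc $[s_\xi,\ell]$. So $M_t$ is embedded. If $w<0$, then $u$ has a simple zero in $]\eta,\xi[$, where the wall crosses its mirror image.
\end{demo}

\section{The flow continues while the pocket has positive height}\label{s:curv}

By \eqref{apriori} and Lemma \ref{l:shape}, the only curvature still to be bounded is $-k_1$ on the arc $[s_\xi,\ell]$. We first reduce the question to the rim. In the manner of \cite{EH}, we divide the curvature by a positive function of the angle.

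\begin{lema}\label{l:Q}
For $t<T_*$ we have, on the arc $[s_\xi,\ell[$,
\begin{equation}\label{Qb}
-k_1\le\frac C\ve+2\max_{t'\le t}|k_1({\rm rim},t')|\qquad\text{and}\qquad-k_1\le\frac{C}{r-a(t)} .
\end{equation}
\end{lema}
\begin{demo}
On this arc $0\le\omega\le\pi/2+\Lambda_0\ve$. So $\chi=\cos\big(\frac43(\omega-\frac\pi4)\big)$ lies in $[1/3,1]$, and it equals $1/2$ at the rim. Put $K=-k_1$ and $Q=K/\chi$. Where $K\ge1$, \eqref{ev1} and \eqref{ev2} give
$$\D K\le K^3+CK^2,\qquad\D\chi\ge\tfrac{16}{9}K^2\chi-C,\qquad|\chi_s|\le\tfrac43K .$$
Since $\D Q=\chi^{-1}(\D K-Q\,\D\chi+2\chi_sQ_s)$, there is $C_1$ such that
$$\D Q\le-\tfrac1{18}Q^3+3Q|Q_s|\qquad\text{where }Q\ge C_1 .$$
At the waist $Q<0$, and at $t=0$ we have $Q\le3\Lambda_0/\ve$. The maximum principle gives the first inequality.

For the second, put $x=r-a(t)$ and $Y=xQ$. We have $0\le x\le C$, and $\D x\le C$ by \eqref{speeds}. At both ends of the arc $Y\le0$, and at $t=0$ we have $Y\le3\Lambda_0^2$ by (ii). At a large interior maximum of $Y$ we have $Q\ge C_1$ and $|Q_s|\le Q/x$, so
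$$0\le\D Y=x\,\D Q+Q\,\D x-2Q_sx_s\le\frac Qx\Big(-\frac{Y^2}{18}+3Y+Cx+2\Big).$$
Hence $Y\le C$.
\end{demo}

The next estimate will be used with $\alpha=0$ and with $\alpha=2/3$. Whenever $T_*=T$ we write $\tau=T-t$; then $\tau\le C\ve$.

\begin{prop}\label{p:rim}
Suppose that $T_*=T$ and that $m(t)\ge c'\tau^\alpha$ for $t$ near $T$, where $0\le\alpha<1$. Then $|L|\le C'\tau^{-\alpha}$ on $[0,T[$.
\end{prop}
\begin{demo}
Let $E(t)$ be the integral of $k_1^2\,ds$ over the cap. We have $\frac{d}{dt}\vle(M_t)=-\int_{M_t}(H-\oH)^2$, the functions $\oH$ and $k_2$ are bounded, and $r\ge c$ on the cap. So $\int_0^TE\,dt<\infty$, and $\liminf_{t\to T}\tau E(t)=0$. Choose $t_1$ such that $\tau_1=T-t_1$ is small and $12h_2\tau_1E(t_1)\le1$. On $[t_1,T[$ define
$$\mu(t)=2h_2\big(\tau+\tau_1^{1-\alpha}\tau^\alpha\big).$$
Then $\mu'\le-2h_2$ and $3\mu(t_1)E(t_1)\le1$. Since $\mu\le4h_2\tau_1^{1-\alpha}\tau^\alpha$, we may also assume that $3\mu\le m$ and that $\mu$ is as small as we need.

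We claim that
\begin{equation}\label{zmu}
\Phi:=\mu\,\omega^2-z\le0\quad\text{ on the cap, for }t\in[t_1,T[ .
\end{equation}
Recall that $0\le\omega\le\pi/2$ and $z_s=-\cos\omega$ on the cap. The claim holds at the rim, and at the top because $3\mu\le m$. Integrating from a point of the cap to the rim and using the Cauchy--Schwarz inequality, we have
$$\frac{2\omega}\pi\le\sin\omega\le\int|k_1|\cos\omega\,ds\le\sqrt{E\,z} .$$
So $\omega^2\le3Ez$, and the claim holds at $t=t_1$. At a positive interior maximum of $\Phi$ we would have $\omega>0$ and $2\mu\omega k_1=-\cos\omega$. Then
$$0\le\D\Phi=\mu'\omega^2+2\mu\omega\,\D\omega-2\mu k_1^2+\oH\sin\omega\le-2h_2\omega^2-\frac{\cos^2\omega}{2\mu\omega^2}+h_2+C\mu .$$
For small $\mu$ the right-hand side is negative: use its first term if $\omega\ge1$ and its second term if $\omega\le1$. This proves \eqref{zmu}.

Now put $x=z/\mu$ and consider the part of the cap where $x\le1/4$. There $\omega\le1/2$ by \eqref{zmu}, and therefore
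$$\D(x-x^2)=(1-2x)\,\D x+\frac{2\cos^2\omega}{\mu^2}\ge-\frac{h_2}\mu+\frac{3}{2\mu^2}>|\D\omega| .$$
Take $B\ge3$ so large that $\omega\le B(x-x^2)$ on this part at time $t_1$. The same inequality holds at all later times where $x=0$ or $x=1/4$, so it persists. Letting $z\to0$ we find $|k_1({\rm rim},t)|\le B/\mu\le C'\tau^{-\alpha}$. The first inequality in \eqref{Qb} finishes the proof.
\end{demo}

\begin{coro}\label{c:m0}
If $T_*=T$, then $m(t)\to0$ and $\max|L|\to\infty$ as $t\to T$.
\end{coro}
\begin{demo}
The function $m$ decreases. If its limit were positive, Proposition \ref{p:rim} with $\alpha=0$ would contradict F2. The second claim follows from \eqref{geom}.
\end{demo}

\section{Embedded initial conditions which become singular}\label{s:ex}

We can now list the possible evolutions, and show that all of them occur.

\begin{lema}\label{l:tri}
Exactly one of the following holds.
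\begin{itemize}
\item[(P)] $T_*<T$. This happens if and only if $\max\theta<\pi$ at some time.
\item[(C)] $\min z<0$ at some time. In this case $T=T_*\le C\ve$.
\item[(E)] $T=T_*\le C\ve$, and $w(t)>0$ for every $t\in[0,T[$.
\end{itemize}
Within the setting S, (P) and (C) are open conditions on the initial hypersurface.
\end{lema}
\begin{demo}
The equivalence in (P) comes from Lemma \ref{l:ang}. At a time without a pocket, $z$ is non-increasing in $s$, so $z\ge0$. Hence $\min z<0$ at time $t$ means that $t<T_*$ and $w(t)<0$. If also $T_*<T$, then, since $w$ decreases, we would have $\min z<0$ at time $T_*$, when there is no pocket. So (C) excludes (P). If neither holds, then $T=T_*$ and $w\ge0$ on $[0,T[$. As $w$ decreases strictly, $w>0$. Openness follows from F1.
\end{demo}

\begin{teor}\label{t:ex}
Let $n\ge1$, and let $M^\sigma$ be the family of Lemma \ref{l:fam}, with $\ve$ small.
\begin{itemize}
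\item[a)] For an interval of values of $\sigma$, $M^\sigma$ is embedded, its flow crosses itself, and $\max|L|\to\infty$ at a finite time.
\item[b)] For some $\sigma$ the flow is in case (E). Thus $T<\infty$, $M_t$ is embedded and $h_1\le\oH\le h_2$ for all $t\in[0,T[$, and $\max|L|\to\infty$ as $t\to T$.
\end{itemize}
\end{teor}
\begin{demo}
Let $Z$ be the set of those $\sigma$ for which $z\le0$ at some point of the initial generating curve other than the rim. It is closed, because $z_s=-1$ at the rim. It contains $\sigma_1$ and does not contain $\sigma_2$. For $\sigma_0=\max Z$ there is a pocket with $w(0)\le0$, so by \eqref{speeds} we are in case (C). The same is then true for $\sigma$ slightly greater than $\sigma_0$. For these values $w(0)>0$, so $M^\sigma$ is embedded. This gives a), by Proposition \ref{p:pocket} and Corollary \ref{c:m0}.

The parameters in cases (C) and (P) form disjoint open subsets of $[\sigma_1,\sigma_2]$, which contain $\sigma_1$ and $\sigma_2$ respectively. They cannot cover this interval, so some parameter is in case (E). The rest of b) follows from Propositions \ref{p:oH} and \ref{p:pocket} and Corollary \ref{c:m0}.
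\end{demo}

For $n=1$, either part proves Mayer's conjecture. We show next that the behaviour in a), which is the one he observed, does not depend on the symmetry.

\begin{teor}\label{t:open}
Let $n=1$, and let $M$ be an embedded curve in case (C). Every smooth closed curve which is $C^\infty$-close enough to $M$ is embedded, crosses itself under \eqref{vp}, and has a finite maximal time of existence.
\end{teor}
\begin{demo}
There is $w_0>0$ such that $w\le-w_0$ near $T$. By Corollary \ref{c:m0} we can fix $t_1$ near $T$ so that $m_1=m(t_1)$ is as small as we wish in terms of $w_0$, $\Lambda$ and $h_1$. On the whole curve $M_{t_1}$ the function $z_s=-\sin\theta$ has ten zeroes. They are the two poles and, on each of the two slits, an upper waist, an upper top, a lower top and a lower waist, in this order. All are simple (at the poles, by Hopf's lemma for $\theta$).

Let $\widetilde M_t$, $t\in[0,\widetilde T[$, be the flow of a nearby curve. By F1, $\widetilde T>t_1$, and $\widetilde M_{t_1}$ has a transversal crossing and the same ten simple zeroes. We may assume that at time $t_1$ the tops have heights in $[-2m_1,2m_1]$, the upper waists lie below $-w_0/2$, the lower waists lie above $w_0/2$, $k_1\le2\Lambda$ and $\oH\ge h_1/2$. The last inequality persists, because $\oH$ is $2\pi$ divided by the length. Since $\D k_1\le k_1^3$ and $m_1$ is small, $k_1\le3\Lambda$ for $t_1\le t<t_3:=\min\{\widetilde T,t_1+5m_1/h_1\}$.

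Let $[t_1,t_2[\,\subset[t_1,t_3[$ be the maximal interval on which all the zeroes of $\sin\theta$ are simple. On it the ten zeroes move smoothly, and $k_1<0$ at the tops. So each upper top descends, and each lower top rises, with speed at least $h_1/2$. On each slit the upper top stays above the lower one, because $z$ is strictly monotone between them. It follows that the heights of the tops stay in $[-2m_1,2m_1]$ and that $t_2\le t_1+4m_1/h_1$. An upper waist rises, and a lower waist descends, with speed at most $3\Lambda$. Hence, for small $m_1$, the heights of a waist and of the adjacent top differ by at least $w_0/4$. At any other pair of consecutive zeroes the normals are opposite, so by \eqref{cos} the heights differ by at least $2/\max|k_1|$.

Suppose that $t_2<\widetilde T$. Then these ten differences stay away from zero as $t\to t_2$, so $z_s$ changes sign at least ten times for all $t$ in a neighbourhood of $t_2$. Since $\D\sin\theta=k_1^2\sin\theta$, F3 shows that the zeroes at time $t_2$ are simple. As $t_2<t_3$, this contradicts the maximality of $t_2$. Therefore $\widetilde T=t_2<\infty$.
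\end{demo}

\begin{coro}\label{c:sharp}
Given $\delta>0$, the initial conditions in both parts of Theorem \ref{t:ex} can be chosen $\delta$-close to the unit sphere in Hausdorff distance, $n$-volume and enclosed volume. For $n=1$ they can also be chosen with $\int k_1\,ds>-\pi-\delta$ on every arc.
\end{coro}
\begin{demo}
The first claim is contained in Lemma \ref{l:fam}. For the second, continue $\theta$ along the closed curve. On the successive halves between the poles it takes values in $[j\pi-\Lambda_0\ve,(j+1)\pi+\Lambda_0\ve]$, $j=0,1,2,\dots$ So it cannot decrease by more than $\pi+2\Lambda_0\ve$ along an arc.
\end{demo}

\section{The embedded singularity has multiplicity two}\label{s:two}

Throughout this section the solution is in case (E). Then $0<w<m\to0$, and \eqref{speeds} gives $w\le h_2\tau$. Since $a$ is bounded and $a'\ge-n\Lambda$, the limit
$$r_*=\lim_{t\to T}a(t)\ge\pi/(2\Lambda)$$
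exists. We first show that, compared with the parabolic scale $\sqrt\tau$, the pocket is thin and the rim is far from $r_*$.

\begin{lema}\label{l:m}
$m(t)\le C\tau^{2/3}$ for every $t\in[0,T[$.
\end{lema}
\begin{demo}
Let $A(t)=\int_a^\xi(u-w)_+\,dr$. Since $w>0$, this is the area between the line $z=w$ and the arc $\Gamma$ which goes from the waist to the point of the cap at height $w$. The length of $\Gamma$ is at most $C$, and $\int_\Gamma k_1\,ds\ge-\pi/2$. As $w'<0$,
$$A'\ge\int_\Gamma(H-\oH)\,ds\ge-C .$$
Also $A\le Cm\to0$ as $t\to T$. Hence $A\le C\tau$.

On $[\eta,\xi]$ we have $-C\ve\le u_r\le0$, so $u_{rr}=k_1(1+u_r^2)^{3/2}\le2\Lambda$. Then $u_r^2-4\Lambda(u-w)$ is non-decreasing on $[\eta,\xi]$, and it vanishes at $\xi$. It follows that $\sqrt{u-w}$ has Lipschitz constant at most $\sqrt\Lambda$ there, which gives $A\ge(m-w)^{3/2}/(3\sqrt\Lambda)$. Thus $m\le w+C\tau^{2/3}\le C\tau^{2/3}$.
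\end{demo}

\begin{lema}\label{l:far}
There is $c_1$ such that, with $\rho(t)=c_1\tau^{1/3}$,
$$a(t)\le r_*-3\rho(t)\quad\text{ and }\quad b(t)>r_*+3\rho(t)\quad\text{ for every }t\in[0,T[ .$$
\end{lema}
\begin{demo}
Fix $t$. Put $d=c_2\tau^{1/3}$, with $c_2\le1$ to be chosen, and $R=a(t)+2d$. Suppose that $a(t')\le a(t)+d$ for all $t'\in[t,T[$. For small $\ve$ we have $n\Lambda\tau\le d/2$, so $d\le R-a(t')\le3d$. By \eqref{parab} and Lemma \ref{l:m},
$$0\le u(\cdot,t')\le C_2\tau^{2/3}\quad\text{ on }[a(t'),R],$$
with $C_2$ independent of $c_2$. Let $\Gamma$ be the part of the wall over that interval, let $|\Gamma|\ge d$ be its length, and put $I(t')=\int_{a(t')}^R(R-r)u\,dr\ge0$. Then
$$I'=\int_\Gamma(R-r)\big(\omega_s+(n-1)k_2-\oH\big)\,ds .$$
We integrate the first term by parts as in Lemma \ref{l:oH}. By \eqref{g},
$$\int_\Gamma(R-r)\omega_s\,ds=-\int_\Gamma\omega\sin\omega\,ds\le\int_\Gamma(\cos\omega-1)\,ds=u(R,t')-|\Gamma| .$$
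The other terms contribute at most $3dn\Lambda|\Gamma|\le|\Gamma|/2$. Therefore $I'\le C_2\tau^{2/3}-d/2\le-d/4$ for small $\ve$. Integrating over $[t,T[$ we get $d\tau/4\le I(t)\le2C_2d^2\tau^{2/3}$, that is, $c_2\ge1/(8C_2)$.

We fix $c_2<1/(8C_2)$. Then $a(t')>a(t)+d$ for some $t'>t$, and by \eqref{speeds} $r_*\ge a(t)+d/2$. So $c_1=c_2/6$ gives the first inequality. Finally, Proposition \ref{p:oH} and \eqref{geom} give $b(t)\ge b(t')-h_2\tau\ge a(t')+1/\Lambda-h_2\tau$ for all $t'>t$. Letting $t'\to T$ we obtain the second one.
\end{demo}

Because the rim is so far away, the wall near $r_*$ keeps its initial convexity up to time $T$.

\begin{lema}\label{l:conv}
$k_1\ge\ve/2$ at the points of the wall with $|r-r_*|\le\rho(t)$, for every $t\in[0,T[$.
\end{lema}
\begin{demo}
Fix $t_1<T$ and $r_1$ with $|r_1-r_*|\le\rho(t_1)$, and put $y=r-r_1$. We work on the part of the wall where $|y|\le\rho(t)$, $0\le t\le t_1$. By Lemma \ref{l:far}, on it $a+\rho\le r<b$. So \eqref{apriori}, Lemma \ref{l:shape} and the second inequality in \eqref{Qb} give $|k_1|\le C\tau^{-1/3}$. Since $k_2\ge-C\ve$ by Lemma \ref{l:ang}, \eqref{ev2} yields
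\begin{equation}\label{klow}
\D k_1\ge-C\tau^{-2/3}|k_1|-C\ve .
\end{equation}
By (ii) and \eqref{geom}, $m(0)\ge\ve/\Lambda_0$. Then Lemma \ref{l:m} gives $\rho(0)\ge c\sqrt\ve>\Lambda_0\ve$. By (ii) again, $k_1\ge\ve$ on our region at $t=0$.

We compare $k_1$ with
$$W=\ve\Big(\frac34-C_4\big(T^{1/3}-\tau^{1/3}\big)\Big)-U,\qquad U=C_3\,y^{14}\tau^{-5}.$$
Where $|y|=\rho$ we have $U=C_3c_1^{14}\tau^{-1/3}$. We fix $C_3$ so large that this exceeds $1+|k_1|$. Then $k_1>W$ on the parabolic boundary. Once $C_4$ has been chosen we shall take $\ve$ so small that $C_4T^{1/3}\le1/4$.

At a first point of contact we would have $\D(k_1-W)\le0$ and $|k_1|\le\ve+U$. On the other hand, $\D r$ is bounded and $|y|\le1$, so $\D U\ge5U/\tau-Cy^{12}\tau^{-5}$. For small $\ve$, the term $C\tau^{-2/3}U$ coming from \eqref{klow} is at most $U/\tau$. Hence
$$\D(k_1-W)\ge\Big(\frac{C_4}3-C\Big)\ve\,\tau^{-2/3}+y^{12}\tau^{-6}\big(4C_3y^2-C\tau\big).$$
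The last term is negative only if $y^2\le C\tau$, and then it is at least $-C\tau\ge-C\ve$. None of these constants $C$ depends on $C_4$. So the right-hand side is positive for large $C_4$, and there is no contact. At $y=0$, $t=t_1$ we conclude that $k_1>W\ge\ve/2$.
\end{demo}

\begin{teor}\label{t:two}
Let $n\ge1$, and let $M_t$ be a solution in case (E), such as the one in Theorem \ref{t:ex} b). Put $\Sigma=\{(x,0)\in\re^n\times\re;\ |x|=r_*\}$.
\begin{itemize}
\item[a)] There are constants $c',C'>0$ such that
$$c'\,(T-t)^{-2/3}\le\max_{M_t}|L|\le C'\,(T-t)^{-2/3}\quad\text{ for every }t\in[0,T[ .$$
Outside any neighbourhood of $\Sigma$, $|L|$ stays bounded.
\item[b)] Let $p\in\Sigma$. As $\lambda\to\infty$, the embedded hypersurfaces $\lambda\,(M_{T+\bar t/\lambda^2}-p)$ converge to the hyperplane $z=0$ with multiplicity two. Precisely, in each fixed ball, and uniformly for $\bar t$ in compact subsets of $]-\infty,0[$, they consist of two disjoint graphs over that hyperplane which tend to zero in $C^2$.
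\end{itemize}
\end{teor}
\begin{demo}
Let $G_t$ be the part of the wall where $|r-r_*|\le\rho(t)$. On it $\ve/2\le k_1\le\Lambda$, so its points move with speed at most $C$. By \eqref{parab}, $u(r_*,t')\to0$ as $t'\to T$. Given $t$, choose $t'>t$ with $u(r_*,t')\le\tau$, and follow the point $(r_*,u(r_*,t'))$ backwards along \eqref{vp}. It cannot leave the sets $G_{t''}$, because $C(T-t'')\le\rho(t'')/2$ for small $\ve$. We reach a point $q\in G_t$ with $|r(q)-r_*|\le C\tau$ and $z(q)\le C\tau$.

The arcs of length $\sqrt\tau$ on both sides of $q$ lie in $G_t$. On them $z>0$ and $|z_{ss}|\le\Lambda$, so Taylor's formula gives $|\sin\theta(q)|\le C\sqrt\tau$. By \eqref{Sr} the slope is then small on all of $G_t$, and
\begin{equation}\label{fin}
0<u(r_*,t)\le C\tau,\qquad|u_r(r_*,t)|\le C\sqrt\tau,\qquad\frac\ve2\le u_{rr}\le2\Lambda\ \text{ for }|r-r_*|\le\rho(t).
\end{equation}
By \eqref{high}, in the ball of radius $\rho(t)$ about $p$ the hypersurface $M_t$ consists only of the graphs $z=\pm u(|x|,t)$. For $\tau=|\bar t|/\lambda^2$ we have $\lambda\rho\to\infty$, and \eqref{fin} shows that the rescaled graphs are $O(1/\lambda)$ in $C^2$ on bounded sets. This proves b).

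The lower bound in a) follows from \eqref{geom} and Lemma \ref{l:m}. For the upper bound, let $t$ be so close to $T$ that $C\sqrt\tau\le\ve\rho/8$ for the constant in \eqref{fin}. At $r=r_*-\rho$ we then have $u_r<0$ and $u\ge\ve\rho^2/8$. The first inequality places this point between the top and the waist, so the second gives $m\ge\ve c_1^2\tau^{2/3}/8$. Now apply Proposition \ref{p:rim} with $\alpha=2/3$.

Finally, the curvature is bounded on the arc $[0,s_\xi]$. On the arc $[s_\xi,\ell]$ we have $0\le z\le m\to0$ and $r\ge a\to r_*$. So, for $t$ near $T$, the points of this arc which lie outside a given neighbourhood of $\Sigma$ have $r-a$ bounded away from zero, and \eqref{Qb} bounds their curvature.
\end{demo}

\begin{nota}
The generating curve is a graph over the axis of rotation, as in A3, when $0<\theta<\pi$ away from the pole. Our initial conditions miss this by the arbitrarily small angle $\Lambda_0\ve$, and $\oH$ still lies between positive constants. Nevertheless the singular set $\Sigma$ lies away from the axis, and for $n\ge2$ it is infinite.
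\end{nota}

\end{document}
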